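\documentclass[nonacm]{acmart}

\usepackage{amsmath,amsthm,amsfonts}
\usepackage{boxedminipage}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bigoh}{\mathcal{O}}
\newcommand{\Peb}{\mathrm{Peb}}
\newcommand{\BW}{\mathrm{BW}}
\newcommand{\LS}{\textsc{Lift Selection}}

\newcommand{\pbDef}[3]{%
  \begin{center}
  \begin{boxedminipage}{0.9\textwidth}
  {\sc #1}\\[5pt]
  \begin{tabular}{l p{0.8\textwidth}}
  {\sc Instance}: & #2\\
  {\sc Question}: & #3
  \end{tabular}
  \end{boxedminipage}
  \end{center}
}

\title{Polynomial Calculus Cannot Refute Pebbling Formulas with Few Monomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\emph{Polynomial calculus resolution} (PCR) is the standard proof system for Gr\"obner basis reasoning, and its memory consumption is measured by the number of monomials stored at one time. For resolution, it has been known since 2008 that short and narrow proofs may need a great deal of memory, as witnessed by XOR-substituted \emph{pebbling formulas}. Whether these formulas need much memory in PCR has remained open. Indeed, the known lower bounds on monomial space apply only to formulas that require large resolution width.

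In this paper we settle the question. We prove that a PCR refutation of an XOR-substituted formula that stores at most $m$ monomials yields a semantic refutation of the original formula that stores at most $2m$ variables and downloads no more axioms. Consequently, there are explicit 6-CNF formulas with resolution refutations of length $\bigoh(n)$ and constant width that require monomial space $\Omega(n/\log n)$ over every field. We complement this with upper bounds showing that the separation is optimal. The time-space trade-offs that resolution inherits from black-white pebbling also carry over to PCR, with no asymptotic loss.
\end{abstract}

\maketitle

\section{Introduction}

A refutation of a formula in conjunctive normal form (CNF) can be presented on a blackboard, where each step copies a clause of the formula, infers a new line from the lines on the board, or erases a line. The \emph{space} of the refutation is the size of the board that this requires~\cite{ET01,ABRW02}. In \emph{resolution} the lines are clauses, and one counts clauses. In \emph{polynomial calculus}~\cite{CEI96} and its extension PCR~\cite{ABRW02} the lines are polynomial equations, and one counts monomials. The two measures model the memory used by clause-learning SAT solvers and by Gr\"obner basis computations, respectively. In both cases a basic question is whether a formula that is easy in every other respect can still be hard for memory. For a general introduction we refer to the survey by Nordstr\"om~\cite{Nor13}.

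For resolution the answer is known. Atserias \& Dalmau~\cite{AD08} showed that space is essentially at least \emph{width}, the size of the largest clause needed in a refutation. Ben-Sasson \& Nordstr\"om~\cite{BN08,BN11} showed that the converse fails badly. Their \emph{substitution theorem} says that if every variable of a formula $F$ is replaced by the XOR of two new variables, then refuting the resulting formula $F[\oplus]$ requires as many \emph{clauses} in memory as refuting $F$ requires \emph{variables}. When $F$ encodes a pebble game, this gives formulas with refutations of linear length and constant width that need space $\Omega(n/\log n)$, together with a collection of time-space trade-offs.

For PCR the picture is less complete. Lower bounds on monomial space were first proved for formulas with wide clauses~\cite{ABRW02}, and later for formulas with clauses of bounded size~\cite{FLNRT15,BG15}. Filmus et al.~\cite{FLMNV13} proved that the monomial space of $F[\oplus]$ is at least linear in the resolution width of $F$. Galesi, Ko{\l}odziejczyk \& Thapen~\cite{GKT19} obtained the square root of the width as a lower bound without any substitution. These results separate space from size and from degree, but always by means of formulas that require large resolution width, so they say nothing about pebbling formulas. For the latter, Huynh \& Nordstr\"om~\cite{HN12} and Beck, Nordstr\"om \& Tang~\cite{BNT13} proved trade-offs between size and space. The second of these papers is the closest to ours. It extends the substitution theorem to PCR by a random restriction, at the cost of a factor logarithmic in the size of the refutation. Since a refutation in small space may be exponentially long, this gives no lower bound on space alone (see also~\cite{FLMNV15} for a discussion of pebbling formulas in PCR). To the best of our knowledge, no superconstant lower bound on monomial space has been proved for any family of formulas refutable in constant resolution width. Can algebraic reasoning, given enough time, refute all such formulas with few monomials?

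In this paper we show that it cannot, by extending the substitution theorem to PCR with only a constant-factor loss. The proof has a parallel in a different area. To evaluate quantified Boolean formulas with few existential variables, Eriksson et al.~\cite{ELOOPR24} first give each branch of the evaluation its own \emph{fresh copies} of the remaining variables. This leaves the task of choosing one clause from each of a few families so that no two choices clash. They then shrink the families with the sunflower lemma: a few choices can block only a few \emph{petals}, so only the \emph{core} of a large sunflower matters. Our proof has two similar ingredients, with periods of time in place of branches.

After fixing notation (Section~\ref{sec:prelim}), we prove the substitution theorem in Section~\ref{sec:subst} as follows. First, we show that any $m$ monomials have a core of at most $2m$ variables of $F$, outside of which the monomials have many petals. Our petals are single variables of $F$, so Hall's theorem can take the place of the sunflower lemma, as it does in earlier work on space~\cite{ABRW02,BN08}. Second, we give a variable a fresh copy at every moment when it is outside the core, and we restrict each copy separately. The goal is to set every monomial that reaches outside the core to zero. Unlike in~\cite{ELOOPR24}, the number of choices to be made is not bounded in terms of the parameter, since it grows with the length of the refutation. The decisive observation is that a copy can be in demand at only two moments, namely when it is created and when it is discarded. Hence a single matching makes all choices at once, however long the refutation is.

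In Section~\ref{sec:pebbling} we apply the theorem to pebbling formulas. For every directed acyclic graph $G$ with one sink and indegree at most two, and over every field, the formula $\Peb_G[\oplus]$ requires monomial space at least $\BW(G)/4-1$, where $\BW(G)$ is the black-white pebbling price. The number of axiom downloads is preserved, so we also obtain trade-offs, including a quadratic one for constant space. In Section~\ref{sec:upper} we give matching upper bounds. They show that monomial space can be $\Theta(n/\log n)$ for formulas with resolution refutations of length $\bigoh(n)$ and width $6$, and that no larger gap between resolution length and monomial space is possible. Section~\ref{sec:discussion} concludes with some open questions.

\section{Preliminaries}\label{sec:prelim}

This section recalls the proof systems and the substitutions that we use. We write $[n]$ for $\{1,\dots,n\}$ and identify $1$ with ``true''. A \emph{clause} is a disjunction of literals and a \emph{term} is a conjunction of literals. The empty term is the constant $1$. For Boolean functions $\Phi$ and $\Psi$, the notation $\Phi\models\Psi$ means that every assignment satisfying $\Phi$ satisfies $\Psi$.

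\paragraph{Resolution and PCR}
A refutation of a CNF formula $F$ is a sequence of \emph{configurations} (sets of lines) that starts with the empty set. Each step is a \emph{download} of a clause of $F$, an inference, or an erasure.

In resolution, the inference rules derive $A\lor B$ from $A\lor x$ and $B\lor\overline{x}$, and derive $A\lor B$ from $A$. The last configuration must contain the empty clause. The \emph{length} is the number of steps, the \emph{width} is the largest size of a clause, and the \emph{clause space} is the largest size of a configuration. Resolution is \emph{implicationally complete}: a non-tautological clause implied by a set of clauses can be derived from that set, using only the variables of the set and the clause.

In PCR over a field $\mathbb{F}$, each literal is a formal variable and a line is a polynomial $p$, read as the equation $p=0$. A clause is downloaded as the product of the negations of its literals. An inference writes $x^2-x$ or $x+\overline{x}-1$, a linear combination of two lines, or the product of a line and a variable. The last configuration must contain the polynomial $1$. The \emph{size} is the total number of monomials written, the \emph{degree} is the largest degree of a line, and the \emph{monomial space} is the largest number of monomials in a configuration. Our lower bounds hold even if repeated monomials are counted only once. Over every field, a resolution refutation of length $L$, width $w$ and clause space $s$ can be simulated by a PCR refutation of size $\bigoh(wL)$, degree $\bigoh(w)$ and monomial space $s+\bigoh(1)$ that makes the same downloads~\cite{ABRW02}.

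\paragraph{Semantic Refutations.}
A \emph{semantic refutation} of $F$ is a sequence of Boolean functions $\Phi_0,\dots,\Phi_T$ with $\Phi_0\equiv1$ and $\Phi_T\equiv0$ in which every \emph{step} $i\in[T]$ is of one of two kinds:
\begin{itemize}
\item an inference, where $\Phi_{i-1}\models\Phi_i$, or
\item a download of a clause $C_i\in F$, where $\Phi_{i-1}\land C_i\models\Phi_i$.
\end{itemize}
The refutation has \emph{variable space} at most $s$ if every $\Phi_t$ depends on at most $s$ variables (cf.~\cite{Raz18}). It has \emph{term space} at most $m$ if every $\Phi_t$ can be written as $\varphi(\mu_1,\dots,\mu_r)$, where $r\le m$, the $\mu_j$ are terms, and $\varphi$ is an arbitrary Boolean function. Term space is the space measure of the \emph{functional calculus} of Alekhnovich et al.~\cite{ABRW02}, who also made the following observation.

\begin{lemma}\label{lem:pcr}
A PCR refutation of $F$ over any field, with monomial space $m$ and $L$ downloads, yields a semantic refutation of $F$ with term space at most $m$ and $L$ downloads.
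\end{lemma}
\begin{proof}
Evaluate polynomials on Boolean assignments, giving $\overline{x}$ the value $1-x$. Let $\Phi_t$ be true exactly when all polynomials of the $t$-th configuration vanish. The rules are sound, so this is a semantic refutation with the same downloads. Every monomial is either identically zero or takes the same values as a term, and $\Phi_t$ is determined by the values of the monomials in the configuration.
\end{proof}

\paragraph{Substitutions and Lifts.}
Following~\cite{BN11}, a function $g\colon\{0,1\}^d\to\{0,1\}$ is \emph{non-authoritarian} if it can still take both values after any one of its arguments has been fixed to any value. The main example is the binary XOR function $\oplus$.

Let $F$ be a CNF formula with variables $z_v$ for $v\in V$. For each $v$ we introduce a \emph{block} of new variables $y_v=(y_{v,1},\dots,y_{v,d})$. For a clause $C$, let $C[g]$ be a CNF formula on the blocks of the variables of $C$ that is equivalent to $C$ with each $z_v$ replaced by $g(y_v)$. Let $F[g]$ be the conjunction of $C[g]$ over all $C\in F$. For $g=\oplus$ we use the usual encoding, which has $2^{|C|}$ clauses of size $2|C|$. For a term $\mu$ on the new variables, $B(\mu)\subseteq V$ is the set of those $v$ for which $\mu$ contains a literal from the block $y_v$. For a set $\cA$ of terms we put $B(\cA)=\bigcup_{\mu\in\cA}B(\mu)$.

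A \emph{local lift} is a map $\ell\colon\{0,1\}\to\{0,1\}^d$ with $g(\ell(b))=b$ for both values of $b$. A \emph{lift} $\lambda$ consists of one local lift $\lambda_v$ for every $v\in V$. It maps an assignment $z$ to the assignment $\lambda(z)$ given by $y_v=\lambda_v(z_v)$. Thus, $z$ satisfies a clause $C$ if and only if $\lambda(z)$ satisfies $C[g]$. We say that $\lambda$ \emph{kills} a term $\mu$ if $\mu(\lambda(z))=0$ for all $z$.

If $g$ is non-authoritarian, then for every literal in a block there is a local lift $\ell$ such that both $\ell(0)$ and $\ell(1)$ falsify the literal. For example, when $g=\oplus$, the literal $y_{v,1}$ is falsified by $b\mapsto(0,b)$ and its negation by $b\mapsto(1,1-b)$. A term $\mu$ can therefore be killed by choosing the local lift of any single $v\in B(\mu)$.

\section{A Substitution Theorem for Monomial Space}\label{sec:subst}

We show that small term space for $F[g]$ implies small variable space for $F$. Throughout the section, $g$ is non-authoritarian. Composing a refutation of $F[g]$ with any one lift gives a refutation of $F$, and if the lift kills all wide terms then this refutation has small variable space. This is the argument of Beck et al.~\cite{BNT13}, which uses a random restriction that goes back to~\cite{Ben09}. However, a long refutation can contain a surviving wide term for every possible lift. We will therefore let the lift change from step to step, and we start by identifying the part of it that must be kept.

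Let $\cM$ be a set of terms and let $H\subseteq V$. A term $\mu\in\cM$ is \emph{inner} if $B(\mu)\subseteq H$, and \emph{outer} otherwise. The elements of $B(\mu)\setminus H$ are the \emph{petals} of $\mu$. We call $H$ a \emph{core} of $\cM$ if
\[
  |B(\cA)\setminus H|\ \ge\ 2|\cA|
  \qquad\text{for every set $\cA\subseteq\cM$ of outer terms.}
\]

\begin{lemma}\label{lem:core}
Every set $\cM$ of at most $m$ terms has a core of size at most $2m$.
\end{lemma}
\begin{proof}
Among the sets $\cS\subseteq\cM$ with $|B(\cS)|\le2|\cS|$, choose one that is maximal under inclusion. Such a set exists since the empty set qualifies. Let $H=B(\cS)$, so that $|H|\le 2m$. All terms of $\cS$ are inner, so any set $\cA$ of outer terms is disjoint from $\cS$. If $|B(\cA)\setminus H|<2|\cA|$, then $\cA$ is nonempty and
\[
  |B(\cS\cup\cA)|=|H|+|B(\cA)\setminus H|<2|\cS|+2|\cA|=2|\cS\cup\cA|,
\]
which contradicts the maximality of $\cS$.
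\end{proof}

The configuration at time $t$ takes part in two steps, namely $t$ and $t+1$. We want the lifts used in these two steps to turn it into the same function, and we want this function to depend only on the core. This leads to the following problem.

\pbDef{\LS}
{An integer $T\ge1$ and, for every $0<t<T$, a finite set $\cM_t$ of terms with a core $H_t$.}
{Are there lifts $\lambda^1,\dots,\lambda^T$ such that, for every $0<t<T$,\newline
(1) $\lambda^t_v=\lambda^{t+1}_v$ for all $v\in H_t$, and\newline
(2) both $\lambda^t$ and $\lambda^{t+1}$ kill every outer term of $\cM_t$?}

Here and below, the outer terms of $\cM_t$ and their petals are taken with respect to $H_t$. No relation between the cores at different times is assumed. The next lemma is the heart of the paper.

\begin{lemma}\label{lem:select}
Every instance of \LS{} is a yes-instance.
\end{lemma}
\begin{proof}
We first create the fresh copies. For each $v\in V$, partition the set $[T]$ of steps into intervals by cutting between $t$ and $t+1$ exactly when $v\notin H_t$. A \emph{copy} of $v$ is a pair $(v,I)$, where $I$ is one of these intervals. Let $v^{i}$ be the copy of $v$ whose interval contains step $i$. We will choose one local lift for every copy, and let $\lambda^i_v$ be the local lift of $v^i$. Condition~(1) then holds automatically, since $v^t=v^{t+1}$ whenever $v\in H_t$.

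To satisfy condition~(2), define a \emph{request} to be a triple $(t,i,\mu)$ where $0<t<T$, $i\in\{t,t+1\}$, and $\mu$ is an outer term of $\cM_t$. It stands for the requirement that $\lambda^i$ kill $\mu$. Form a bipartite graph between requests and copies in which $(t,i,\mu)$ is adjacent to $v^i$ for every petal $v\in B(\mu)\setminus H_t$. For a set $R$ of requests, let $N(R)$ be its neighbourhood. The requests with the same pair $(t,i)$ form a \emph{group}. The graph has two properties.

\begin{enumerate}[(a)]
\item \emph{Every subset $R$ of a group satisfies $|N(R)|\ge2|R|$.}
Let the group be $(t,i)$ and let $\cA$ be the set of terms occurring in $R$. Then $|\cA|=|R|$ and $N(R)=\{v^i : v\in B(\cA)\setminus H_t\}$. The claim follows since $H_t$ is a core.

\item \emph{Every copy has neighbours in at most two groups.}
Suppose that the copy $(v,\{a,\dots,b\})$ is adjacent to $(t,i,\mu)$. Then $a\le i\le b$. Moreover, $v\notin H_t$, so the partition for $v$ has a cut between $t$ and $t+1$. If $i=t$, then $i$ is the last step of its interval and $(t,i)=(b,b)$. If $i=t+1$, then $i$ is the first step of its interval and $(t,i)=(a-1,a)$.
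\end{enumerate}

Now let $R$ be any set of requests, and let $R_1,\dots,R_q$ be its intersections with the groups. Using first~(a) and then~(b), we get
\[
  2|R|=\sum_{j=1}^{q}2|R_j|\ \le\ \sum_{j=1}^{q}|N(R_j)|\ \le\ 2|N(R)|.
\]
By Hall's theorem~\cite{Hall35}, there is a matching that covers all requests.

Suppose that a copy is matched to the request $(t,i,\mu)$. Then the copy is $v^i$ for some $v\in B(\mu)$. Choose a literal of $\mu$ in the block $y_v$, and give the copy a local lift that falsifies this literal on both inputs. Each copy is matched at most once, so these choices do not conflict. Unmatched copies receive arbitrary local lifts. For every request $(t,i,\mu)$ the lift $\lambda^i$ now kills $\mu$, which is condition~(2).
\end{proof}

We can now prove the substitution theorem.

\begin{theorem}\label{thm:subst}
Let $F$ be a CNF formula and let $g$ be non-authoritarian. If $F[g]$ has a semantic refutation with term space at most $m$ and $L$ downloads, then $F$ has a semantic refutation with variable space at most $2m$ and $L$ downloads.
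\end{theorem}
\begin{proof}
Let $\Phi_0,\dots,\Phi_T$ be the refutation of $F[g]$. For $0<t<T$, let $\cM_t$ be a set of at most $m$ terms whose values determine $\Phi_t$. By Lemma~\ref{lem:core}, $\cM_t$ has a core $H_t$ with $|H_t|\le2m$. Let $\lambda^1,\dots,\lambda^T$ be the lifts given by Lemma~\ref{lem:select}.

Fix $0<t<T$ and an assignment $z$. By condition~(2), every outer term of $\cM_t$ is false on both $\lambda^t(z)$ and $\lambda^{t+1}(z)$. By condition~(1), every inner term has the same value on these two assignments, and this value depends only on the $z_v$ with $v\in H_t$. Hence
\[
  f_t(z):=\Phi_t(\lambda^t(z))=\Phi_t(\lambda^{t+1}(z))
\]
is a function of at most $2m$ variables. Put $f_0\equiv1$ and $f_T\equiv0$. Since $\Phi_0$ and $\Phi_T$ are constant, for every step $i\in[T]$ and every $z$ we have
\[
  f_{i-1}(z)=\Phi_{i-1}(\lambda^i(z))
  \qquad\text{and}\qquad
  f_{i}(z)=\Phi_{i}(\lambda^i(z)).
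\]

It remains to check that $f_0,\dots,f_T$ is a refutation of $F$. If step $i$ is an inference, then $\Phi_{i-1}\models\Phi_i$, and therefore $f_{i-1}\models f_i$. Otherwise, step $i$ downloads a clause $A$ of $C[g]$ for some $C\in F$. Let $z$ satisfy $f_{i-1}\land C$. Then $\lambda^i(z)$ satisfies $\Phi_{i-1}$ and $C[g]$. In particular it satisfies $A$, and hence $\Phi_i$. Thus $f_{i-1}\land C\models f_i$, and step $i$ becomes a download of $C$.
\end{proof}

Together with Lemma~\ref{lem:pcr}, this gives the following analogue of Theorem~2.1 in~\cite{BN11}.

\begin{corollary}\label{cor:syntactic}
Let $F$ have clauses of size at most $w$ and let $g$ be non-authoritarian. If $F[g]$ has a PCR refutation over some field with monomial space $m$ and $L$ downloads, then $F$ has a resolution refutation with at most $L$ downloads in which every configuration mentions at most $4m+w$ variables.
\end{corollary}
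\begin{proof}
Let $f_0,\dots,f_T$ be the semantic refutation obtained from Lemma~\ref{lem:pcr} and Theorem~\ref{thm:subst}. Let $D_t$ be the set of non-tautological clauses that are implied by $f_t$ and mention only variables on which $f_t$ depends. Then $D_t$ is equivalent to $f_t$, the set $D_0$ is empty, and $D_T$ contains the empty clause. To pass from $D_{i-1}$ to $D_i$, download the clause of step $i$ if there is one, derive $D_i$ by implicational completeness, and erase everything else. This involves at most $2m+2m+w$ variables.
\end{proof}

A configuration on $4m+w$ variables contains only clauses of size at most $4m+w$. Hence Corollary~\ref{cor:syntactic} contains, up to constants, the lower bound in terms of width due to Filmus et al.~\cite{FLMNV13}.

\section{The Pebbling Formulas}\label{sec:pebbling}

We now turn to formulas whose variable space is far larger than their width. In this section and the next, a \emph{DAG} is a directed acyclic graph with indegree at most two and a unique sink $\tau$. The \emph{pebbling formula} $\Peb_G$ of a DAG $G$ consists of the \emph{sink clause} $\overline{z_\tau}$ and, for every vertex $v$, the \emph{vertex clause}
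\[
  z_v\lor\bigvee_{u\text{ a predecessor of }v}\overline{z_u}.
\]
Thus $\Peb_G[\oplus]$ is a 6-CNF formula with $\bigoh(|V(G)|)$ clauses.

The \emph{black-white pebble game} on $G$ starts with no pebbles and has the following moves. A white pebble may be placed on any empty vertex, and a black pebble may be removed from any vertex. If all predecessors of $v$ carry pebbles, then a white pebble may be removed from $v$, and a black pebble may be placed on $v$ if $v$ is empty. A \emph{pebbling} of $G$ is a sequence of moves that ends with a black pebble on $\tau$ and no other pebbles. Its \emph{time} is the number of moves and its \emph{space} is the largest number of pebbles present at once. The least space of a pebbling is denoted by $\BW(G)$. A pebbling is \emph{black} if it uses no white pebbles.

Ben-Sasson~\cite{Ben09} showed how to extract a pebbling from a resolution refutation of $\Peb_G$ with small variable space (see~\cite{JT25} for algebraic proof systems). We need the semantic version of this fact, and include a short proof that again uses fresh copies.

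\begin{lemma}\label{lem:extract}
If $\Peb_G$ has a semantic refutation with variable space at most $s$ and $L$ downloads, then $G$ has a pebbling with space at most $2s+4$ and time at most $4L$.
\end{lemma}
\begin{proof}
Let $f_0,\dots,f_T$ be the refutation. For $i\in[T]$, let $U_i$ be the set of vertices $v$ such that $f_{i-1}$ or $f_i$ depends on $z_v$, or $z_v$ occurs in a clause downloaded in step $i$. Then $|U_i|\le2s+3$. In this proof, a \emph{copy} of $v$ is a pair $(v,I)$, where $I$ is a maximal interval of steps $i$ with $v\in U_i$. We treat each copy as a new Boolean variable.

In step $i$, rename each $z_v$ with $v\in U_i$ to the copy of $v$ whose interval contains $i$. If $f_t$ depends on $z_v$, then $0<t<T$ and $v\in U_t\cap U_{t+1}$, so $f_t$ is renamed in the same way in steps $t$ and $t+1$. The result is therefore a semantic refutation of the set of renamed downloaded clauses, and this set is unsatisfiable.

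Let $Z$ be the least set of copies with the following property: if all negated variables of a renamed vertex clause are in $Z$, then so is its positive variable. Setting exactly the copies in $Z$ to true satisfies all renamed vertex clauses, so it must falsify a renamed sink clause. Hence $Z$ contains a copy $c^*$ of $\tau$. Delete all other copies of $\tau$ from $Z$. They do not occur negated in any renamed vertex clause, because $\tau$ has no successors. Thus, for every $c=(v,I)\in Z$ we can choose a step $i(c)\in I$ that downloads a clause whose renamed version has positive variable $c$ and all negated variables in $Z$. Distinct copies receive distinct steps, so $|Z|\le L$.

We construct the pebbling by doing the following for $i=1,\dots,T$.
\begin{enumerate}[(i)]
\item For every $(v,I)\in Z$ with $i=\min I$, place a white pebble on $v$.
\item If $i=i(c)$ for some $c=(v,I)\in Z$, remove the white pebble from $v$ and place a black pebble on $v$.
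\item For every $(v,I)\in Z\setminus\{c^*\}$ with $i=\max I$, remove the pebble from $v$.
\end{enumerate}
The moves in~(i) are legal because different copies of a vertex have disjoint intervals and $Z$ contains only one copy of $\tau$. The moves in~(ii) are legal because every predecessor of $v$ has a copy in $Z$ whose interval contains $i$, and so carries a pebble. The pebbles removed in~(iii) are black because $i(c)\in I$ for every $c=(v,I)\in Z$. In the end, only the black pebble on $\tau$ remains. During round $i$ all pebbles lie in $U_i\cup\{\tau\}$, so the space is at most $2s+4$. There are at most $4|Z|\le4L$ moves.
\end{proof}

Applying Lemma~\ref{lem:pcr}, Theorem~\ref{thm:subst} and Lemma~\ref{lem:extract} in turn gives our main lower bound.

\begin{theorem}\label{thm:pebbling}
Let $G$ be a DAG and let $g$ be non-authoritarian. If $\Peb_G[g]$ has a PCR refutation over some field with monomial space $m$ and $L$ downloads, then $G$ has a pebbling with space at most $4m+4$ and time at most $4L$. In particular, $m\ge\BW(G)/4-1$.
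\end{theorem}

To instantiate the theorem we use two classical families of graphs (see also~\cite{Nor13}).

\begin{theorem}[\cite{GT78}]\label{thm:GT}
There are explicit DAGs $G_n$ with $\Theta(n)$ vertices and $\BW(G_n)=\Omega(n/\log n)$.
\end{theorem}

\begin{theorem}[\cite{LT82}]\label{thm:LT}
There are explicit DAGs $G'_n$ with $\Theta(n)$ vertices that have black pebblings with space $\bigoh(1)$, and for which every pebbling with space $s=\bigoh(\sqrt n)$ has time $\Omega(n^2/s^2)$.
\end{theorem}

\begin{corollary}\label{cor:lower}
Over every field, each PCR refutation of $\Peb_{G_n}[\oplus]$ has monomial space $\Omega(n/\log n)$, and each PCR refutation of $\Peb_{G'_n}[\oplus]$ with monomial space $m=\bigoh(\sqrt n)$ makes $\Omega(n^2/m^2)$ downloads.
\end{corollary}

Up to constant factors, Theorem~\ref{thm:pebbling} is Theorem~2.4 of~\cite{BN11} with monomial space in place of clause space. The other pebbling trade-offs proved there for resolution, including the superpolynomial and exponential ones, therefore hold for PCR with the same asymptotic parameters. We also remark that the proof uses nothing about PCR beyond Lemma~\ref{lem:pcr}. It applies equally to any sound system that reasons with polynomial equations or inequalities over the literals, provided that space is measured in monomials.

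\section{Upper Bounds}\label{sec:upper}

We complement the lower bounds by showing that they are tight. The first ingredient is the standard simulation of black pebblings~\cite{BIW04,BN11}.

\begin{lemma}\label{lem:black}
If a DAG $G$ has a black pebbling with time $t$ and space $s$, then $\Peb_G[\oplus]$ has a resolution refutation with length $\bigoh(t)$, width at most $6$ and clause space $\bigoh(s)$.
\end{lemma}
\begin{proof}
For every pebbled vertex $v$, keep the two clauses expressing $y_{v,1}\oplus y_{v,2}=1$ in memory. When a pebble is placed on $v$, download the at most eight clauses that encode the vertex clause of $v$. Together with the clauses stored for the predecessors of $v$, they imply the two clauses for $v$. Only six variables are involved, so implicational completeness gives a derivation of constant length and width at most $6$, after which the auxiliary clauses are erased. When a pebble is removed, erase its two clauses. Finally, download the two clauses that encode the sink clause and derive the empty clause.
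\end{proof}

\begin{theorem}\label{thm:separation}
There are explicit 6-CNF formulas $F_n$ with $\Theta(n)$ clauses such that, over every field,
\begin{enumerate}[(1)]
\item $F_n$ has a resolution refutation of length $\bigoh(n)$ and width at most $6$, and a PCR refutation of size $\bigoh(n)$ and degree $\bigoh(1)$, and
\item the least monomial space of a PCR refutation of $F_n$ is $\Theta(n/\log n)$.
\end{enumerate}
Moreover, every formula with a resolution refutation of length $\bigoh(n)$ has a PCR refutation with monomial space $\bigoh(n/\log n)$.
\end{theorem}
\begin{proof}
Let $F_n=\Peb_{G_n}[\oplus]$, with $G_n$ as in Theorem~\ref{thm:GT}. Pebbling the vertices in topological order and then clearing all of them except the sink takes time $\bigoh(n)$. Hence~(1) follows from Lemma~\ref{lem:black} and the simulation of resolution by PCR. The lower bound in~(2) is Corollary~\ref{cor:lower}.

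For the last claim, Hopcroft, Paul \& Valiant~\cite{HPV77} proved that every DAG with $\bigoh(n)$ vertices has a black pebbling with space $\bigoh(n/\log n)$. Apply this to the graph of inferences of a resolution refutation of length $\bigoh(n)$, and keep the pebbled clauses in memory, as in~\cite{ET01}. This gives clause space $\bigoh(n/\log n)$, and the simulation gives the same bound on monomial space. The upper bound in~(2) is a special case.
\end{proof}

Similarly, Lemma~\ref{lem:black} shows that $\Peb_{G'_n}[\oplus]$ has PCR refutations of linear size, and also PCR refutations with constant monomial space. By Corollary~\ref{cor:lower}, every refutation of the second kind has quadratic size.

Last, we show that Theorem~\ref{thm:subst} has a converse. For a fixed non-authoritarian $g$ and formulas with clauses of bounded size, the term space of $F[g]$ thus coincides with the variable space of $F$ up to constant factors and an additive constant.

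\begin{theorem}
Let $F$ have clauses of size at most $w$ and let $g$ have arity $d$. If $F$ has a semantic refutation with variable space at most $s$, then $F[g]$ has a semantic refutation with term space at most $d(s+w)$.
\end{theorem}
\begin{proof}
Replace $z_v$ by $g(y_v)$ in every function of the refutation. Replace a download of $C$ by steps that conjoin the clauses of $C[g]$ to the current function one at a time, followed by one inference. Every function in the new refutation depends on at most $d(s+w)$ variables, and each variable is a term.
\end{proof}

\section{Discussion}\label{sec:discussion}

We have shown that XOR substitution turns variable space into monomial space, and hence that pebbling formulas are hard for space in PCR. In particular, monomial space is not bounded by any function of resolution width, even for formulas of linear resolution length. In the comparison of space measures by Papamakarios \& Razborov~\cite{PR23}, monomial space lies between width and clause space up to polynomial factors, and Theorem~\ref{thm:separation} separates it from width. Earlier lower bounds on monomial space respond to a refutation one step at a time. Our matching is chosen with the whole refutation in view, so that a local lift can be fixed long before the monomial that it is meant to kill appears.

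Some questions remain. The monomial space of $\Peb_G[\oplus]$ lies between the black-white and the black pebbling price, up to constant factors, and we have not determined it for graphs on which the two prices differ. It would also be interesting to handle substitution by OR. That function is not non-authoritarian, so some literals cannot be falsified by any local lift and Lemma~\ref{lem:select} no longer applies. Finally, the proof uses the fact that different blocks can be lifted independently. Is there a substitute for this independence that gives space lower bounds beyond width for formulas that do not arise from a substitution?

\end{document}
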